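\documentclass[11pt]{article}
\usepackage[english]{babel}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
{\theoremstyle{definition}\newtheorem{definition}[theorem]{Definition}}
{\theoremstyle{definition}\newtheorem{remark}[theorem]{Remark}}
\numberwithin{equation}{section}

\def\K{{\mathbb K}}
\def\F{{\mathbb F}}
\def\W{{\cal W}}
\def\Nil{{\cal N}}
\def\epsilon{\varepsilon}
\def\kappa{\varkappa}
\def\leq{\leqslant}
\def\geq{\geqslant}
\def\sgn{{\rm sgn}}
\def\St{{\rm St}}

\title{Quadratic nil algebras of polynomial growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We construct an infinite dimensional quadratic algebra with finitely many generators whose augmentation ideal is nil. Each defining relation has the shape $ab=0$ or $ab=\pm cd$, and one presentation works over all fields. The algebra has finite Gelfand--Kirillov dimension. Matrices over its augmentation ideal are nilpotent, and this persists under any commutative extension of scalars. Thus the Kurosh problem for finitely presented algebras has a negative answer over every field, even among graded algebras of polynomial growth.

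The proof is combinatorial. It combines a presentation which simulates larger copies of itself with the Capelli identity. As an application, we obtain an infinite finitely presented $p$-group for every prime $p$.
\end{abstract}

\tableofcontents

\section{Introduction}\label{s1}

Kurosh asked whether a finitely generated algebraic algebra, in particular a finitely generated nil algebra, must be finite dimensional. Golod \cite{Go} gave counterexamples over every field by means of the Golod--Shafarevich inequality \cite{GS}. His construction imposes infinitely many relations, since each element is made nilpotent by relations of its own. Whether finitely many relations can suffice is a long-standing question, see \cite{Uf,Sm,Ze}. Iyudu and Shkarin \cite{IS1} single out its quadratic case as one of the hardest problems on quadratic algebras. In \cite{IS2} they recover the Hilbert series and the Koszulity of Sklyanin algebras from Gr\"obner bases, and observe that zero divisors and nilpotents are where this technique stops. In this paper we answer the question.

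Throughout the paper $\K$ is an arbitrary field. For a graded algebra $A$, the symbol $A_n$ denotes its component of degree $n$ and $A_+=A_1\oplus A_2\oplus\dots$. Let $\Sigma$ be a finite set. A {\it rule} on $\Sigma$ is a map $f$ which assigns to every two-letter word $ab$ either $0$ or a signed two-letter word $\pm cd$. A rule defines the quadratic algebra
$$
A(f)=\K\langle\Sigma\rangle/\bigl(ab-f(ab):\ a,b\in\Sigma\bigr).
$$

\begin{theorem}\label{main} There is a rule $f$ on a finite set such that, over every field $\K$, the algebra $A=A(f)$ has the following properties$:$
\begin{itemize}\itemsep=-2pt
\item[\rm (\ref{main}.1)] $A_n\neq\{0\}$ for every $n;$
\item[\rm (\ref{main}.2)] there is $c$ such that $\dim A_n\leq n^c$ for all $n\geq2;$
\item[\rm (\ref{main}.3)] for all $r$ and $d$ there is $N$ such that $Z^N=0$ for every commutative $\K$-algebra $C$ and every $r\times r$ matrix $Z$ with entries in $C\otimes(A_1+{\dots}+A_d)$.
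\end{itemize}
In particular, $A_+$ is a finitely presented infinite dimensional nil algebra of finite Gelfand--Kirillov dimension.
\end{theorem}

\begin{corollary}\label{kur} Over every field there is an infinite dimensional finitely presented algebraic algebra, and there is a finitely presented Jacobson radical algebra which is not nilpotent. Both can be chosen graded, quadratic and of polynomial growth.
\end{corollary}

\begin{corollary}\label{grp} For every prime $p$ there is an infinite finitely presented group in which the order of each element is a power of $p$.
\end{corollary}

The closest earlier results are as follows. Lenagan and Smoktunowicz \cite{LS} constructed infinite dimensional finitely generated nil algebras of polynomial growth over countable fields. Bell and Young \cite{BY} obtained arbitrarily slow superpolynomial growth over all fields. These constructions use infinitely many relations. Ivanov-Pogodaev and Kanel-Belov \cite{IK} constructed an infinite finitely presented nil semigroup, which controls the powers of words but not of their linear combinations.

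We also recall a 2026 announcement by OpenAI of a finitely presented infinite dimensional nil algebra over $\F_2$, obtained by a hierarchical simulation and applied, through Steinberg groups, to periodic groups. We have not been able to consult it, and no result from it is used. We claim no priority for the bare existence statements over $\F_2$ and for $p=2$, nor for the idea of passing to Steinberg groups. We know of no earlier finitely presented example in characteristic zero, and of none of polynomial growth over any field.

Two of our tools are borrowed. Encoding the steps of a Turing machine by defining relations goes back to Post and Markov. The idea of a local system which runs its own description, and so simulates a larger system of the same kind, is due to G\'acs \cite{Ga}. We follow the version with growing scale developed for tilings by Durand, Romashchenko and Shen \cite{DRS}.

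We build a sequence of quadratic algebras, each of which embeds in the previous one by means of long blocks of letters. This makes them infinite dimensional. Every long non-zero word in one algebra comes, apart from its two ends, from the next algebra. We use this to reduce the nilpotency of a $D\times D$ matrix to that of a $3D\times3D$ matrix over the next algebra. Meanwhile, blocks are alternating functions of certain labels, and the number of labels is multiplied by $16$ at each step. Since $16>3^2$, the Capelli identity eventually applies. The main difficulty is that the powers of a matrix involve all words, including those which record unfinished or meaningless computations. The relations are arranged so that these words cancel too.

Section~\ref{s2} contains two general lemmas. The algebras are defined in Section~\ref{s3}, and the embeddings are constructed in Section~\ref{s4}. Theorem~\ref{main} is proved in Section~\ref{s5} and the corollaries in Section~\ref{s6}. Only Corollary~\ref{grp} depends on cited results.

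\section{General background}\label{s2}

Let $A=A(f)$ for a rule $f$ on $\Sigma$, and let $C$ be a commutative unital $\K$-algebra. A {\it piece} is a word of length $1$ or $2$. A {\it $D$-matrix} over $A$ is an element
$$
Y=\sum_{z}Y_z\,z\in M_D(C)\otimes A,\qquad Y_z\in M_D(C),
$$
where $z$ runs over the pieces. We denote by $Y^{[n]}$ the degree $n$ component of the series $1+Y+Y^2+\dots$. That is,
\begin{equation}\label{Yn}
Y^{[n]}=\sum Y_{z_1}\dots Y_{z_k}\ z_1\dots z_k,
\end{equation}
where the sum is over all sequences of pieces of total length $n$.

\begin{definition}\label{defN} The algebra $A$ satisfies $\Nil(D)$ if there is $N$ such that $Y^{[n]}=0$ for all $n\geq N$, all $C$ and all $D$-matrices $Y$.
\end{definition}

\begin{lemma}\label{lin} If $A$ satisfies $\Nil(D)$ for every $D$, then it satisfies $(\ref{main}.3)$.
\end{lemma}

\begin{proof} Adjoining a unit, we may assume that $C$ is unital. Write $Z=\sum_{1\leq|w|\leq d}Z_w\,w$ with $Z_w\in M_r(C)$, and let $t$ be a central variable. Consider the matrix $Y$ with $r\times r$ blocks, indexed by the words $u$ of length less than $d$, whose only non-zero blocks are
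$$
Y_{u,ua}=I_r\,a\quad(a\in\Sigma,\ |u|\leq d-2),\qquad Y_{u,\varnothing}=t\sum_{a\in\Sigma}Z_{ua}\,a.
$$
This is a $D$-matrix with coefficients in $C[t]$, where $D$ depends only on $r$, $d$ and $|\Sigma|$. Splitting a path from $\varnothing$ to $\varnothing$ at its visits to $\varnothing$, we see that the $(\varnothing,\varnothing)$ block of $\sum_kY^k$ is $\sum_kt^kZ^k$. By $\Nil(D)$, this series has no terms of degree $\geq N$ in $A$. All terms of $Z^N$ have degree $\geq N$. Hence $Z^N=0$.
\end{proof}

A function of several arguments is {\it alternating} if it vanishes when two arguments coincide and changes sign when two arguments are swapped. The next lemma is the Capelli identity for matrices.

\begin{lemma}\label{cap} Let $U$ be a finite set, $t>D^2$, and let $g:U^t\to A$ be alternating. Then for any $B_0,\dots,B_t\in M_D(C)$ and any $X_u\in M_D(C)$, $u\in U$,
$$
\sum_{u_1,\dots,u_t\in U}B_0X_{u_1}B_1\dots X_{u_t}B_t\otimes g(u_1,\dots,u_t)=0.
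$$
\end{lemma}

\begin{proof} Order $U$ linearly. The sum equals $\sum_{u_1<\dots<u_t}h(X_{u_1},\dots,X_{u_t})\otimes g(u_1,\dots,u_t)$, where
$$
h(X_1,\dots,X_t)=\sum_\sigma\sgn(\sigma)B_0X_{\sigma(1)}B_1\dots X_{\sigma(t)}B_t.
$$
The map $h$ is $C$-multilinear and alternating on a free $C$-module of rank $D^2<t$. Hence $h=0$.
\end{proof}

\section{The algebras $A(P,m)$}\label{s3}

\subsection{Programs}

We use deterministic one-tape Turing machines with a writable track and a read-only track. The read-only alphabet is fixed:
$$
\Omega=\{0,1\}^6\times\{0,1,\#,{\tt blank}\}.
$$
A {\it program} $P$ consists of the following data:
\begin{itemize}\itemsep=-2pt
\item a finite set $Q$ of states, including four distinct states ${\tt start}$, ${\tt abort}$, ${\tt stop}_+$ and ${\tt stop}_-$;
\item a finite writable alphabet $\Gamma$ containing $0$ and $1$;
\item an {\it instruction} for each $q\in Q\setminus\{{\tt abort},{\tt stop}_\pm\}$ and each $(\gamma,\omega)\in\Gamma\times\Omega$.
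\end{itemize}
An instruction specifies a new state, a symbol to be written, a direction (left or right), and whether an {\it exchange} is requested. We identify $P$ with a binary string listing these data. Its length is $|P|$, and states and symbols are numbered by non-negative integers less than $2^{|P|}$.

For the rest of this section we fix a program $P$ and an integer $m\geq\max\{|P|,10\}$, and set
\begin{equation}\label{par}
L=2^{m^2},\qquad m^+=16m,\qquad S=5(m^+)^2.
\end{equation}
Note that $m<S<L/2-1$.

\subsection{Generators}

Each letter of the alphabet $\Sigma=\Sigma(P,m)$ consists of a {\it mark} and of {\it contents}. According to their marks, letters are of four kinds:
\begin{itemize}\itemsep=-2pt
\item a {\it left letter} has an index $\lambda$ with $1\leq\lambda<2L$;
\item a {\it right letter} has an index $\kappa$ with $1\leq\kappa<2L$;
\item an {\it idle head} has both indices $\lambda,\kappa\geq1$, with $\lambda+\kappa=L+1$;
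\item a {\it worker} has both indices $\lambda\geq1$, $\kappa\geq2$, with $\lambda+\kappa=2L+1$, and a {\it memory} $(q,\tau,h,\beta)$. Here $q\in Q$ is the state, $\tau\in\{0,\dots,L^2\}$ is the {\it clock}, $h\in\{0,\dots,m^+\}$ is the {\it hand}, and $\beta\in\{0,1\}$ is the {\it flag}.
\end{itemize}
Idle heads and workers are called {\it heads}. The {\it cell number} of a letter is the integer $\nu\in\{1,\dots,L\}$ congruent modulo $L$ to $\lambda$ or to $1-\kappa$. For heads the two agree. The contents of a letter consist of
\begin{itemize}\itemsep=-2pt
\item a {\it tape symbol} from $\Gamma$, if $\nu\leq S$;
\item a {\it ticket} from $\{1,\dots,m\}$, if $\nu\leq m$;
\item a {\it register} with a value from $\{0,\dots,m^+\}$, if $\nu=L/2$.
\end{itemize}
The remaining letters have no contents. Every choice of a mark and of contents is a letter.

Whenever we write $\lambda(a)$ or $\kappa(a)$, we mean that the letter $a$ has this index. A pair $ab$ is {\it admissible} in the following three cases:
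\begin{itemize}\itemsep=-2pt
\item $a$ is a left letter and $\lambda(b)=\lambda(a)+1$;
\item $b$ is a right letter and $\kappa(a)=\kappa(b)+1$;
\item $\kappa(a)=1$ and $\lambda(b)=1$, in which case $ab$ is called a {\it boundary}.
\end{itemize}
A word is admissible if all its adjacent pairs are. A {\it region} is an admissible word without boundaries, which starts with $\lambda=1$ and ends with $\kappa=1$. It consists of left letters, one head and right letters, in this order. The index $\lambda$ counts positions from its left end, and $\kappa$ from its right end.

Thus a region is either {\it short}, of length $L$ with an idle head, or {\it long}, of length $2L$ with a worker. A short region and each half of a long region is called a {\it block}. The cell numbers in a block are $1,\dots,L$. Let $\W$ be the set of non-empty concatenations of regions.

\subsection{Relations}

A worker {\it scans} the pair $(\gamma,\omega)$ defined as follows. The symbol $\gamma$ is its tape symbol, or $0$ if it has none. The six bits of $\omega$ tell whether $\lambda=1$, whether $\lambda=L$, whether $\lambda>L$, whether the letter has a tape symbol, whether it has a register, and whether it has a register with a non-zero value. The last component of $\omega$ is the $\lambda$-th symbol of the string $P\#{\rm bin}(m^+)$, or ${\tt blank}$ if the string is shorter than $\lambda$. Here ${\rm bin}$ stands for binary notation. Note that a worker does not scan tickets, and that it cannot tell two non-zero register values apart.

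Unless $q\in\{{\tt abort},{\tt stop}_\pm\}$, the state and the scanned pair determine the instruction of the worker. A worker is {\it failing} if at least one of the following holds:
\begin{itemize}\itemsep=-2pt
\item $q={\tt abort}$, or $\tau=L^2$, or $q={\tt stop}_\pm$ and $\lambda\neq L$;
\item its instruction directs it out of the range $1\leq\lambda<2L$;
\item its instruction requests an exchange, and the letter has a register whose value equals $h$.
\end{itemize}

To {\it move a head to the right} means to replace the adjacent marks ``head $(\lambda,\kappa)$, right $\kappa-1$'' by ``left $\lambda$, head $(\lambda+1,\kappa-1)$''. To move it to the left is to make the inverse replacement. The memory travels with the head, while the contents stay in place.

We can now define the rule $f=f_{P,m}$. In (R2)--(R7) we assume that (R1) does not apply. Contents are unchanged unless a change is specified.
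\begin{itemize}
\item[(R1)] If $ab$ is not admissible or contains a failing worker, then $f(ab)=0$.
\item[(R2)] If $a$ is an idle head and $b$ is a right letter, then $f(ab)$ is obtained by moving the head to the right.
\item[(R3)] Let $a$ be a left letter, $b$ an idle head, and let both have tickets. If the tickets are equal, then $f(ab)=0$. Otherwise $f(ab)$ is minus the word obtained by swapping the tickets.
\item[(R4)] If $a$ and $b$ are idle heads, then their indices are $(L,1)$ and $(1,L)$. In $f(ab)$ the first letter becomes a worker with indices $(L,L+1)$ and memory $({\tt start},0,0,0)$, and the second becomes a right letter with $\kappa=L$.
\item[(R5)] Let $ab$ consist of a worker and of its neighbour in the direction given by its instruction. Then $f(ab)$ is obtained by carrying out the instruction. The tape symbol of the worker, if present, is overwritten. If the worker has a register and an exchange is requested, the values of the register and of the hand are swapped and the flag is set to $1$. Then the state is updated, the clock is increased by $1$, and the head is moved.
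\item[(R6)] Let $a$ be a worker in the state ${\tt stop}_\epsilon$, $\epsilon=\pm$. If its flag is $1$ and the tape symbol of $b$ is not $1$, then $f(ab)=0$. Otherwise $f(ab)$ is $\epsilon$ times the word in which $a$ and $b$ become idle heads with indices $(L,1)$ and $(1,L)$.
\item[(R7)] In all other cases $f(ab)=ab$.
\end{itemize}
These cases are disjoint, and none of them changes a cell number. We set $A(P,m)=A(f_{P,m})$. Clearly, the rule does not depend on $\K$.

The rule (R4) merges two short regions into a long one, and (R6) splits a long region into two short ones. The {\it run} of a long region is obtained by applying (R5) to its worker until either the worker is failing or (R6) applies. Since the clock increases, every run is finite. Its {\it result} is either $0$ or $\pm\rho'\rho''$ with short regions $\rho'$ and $\rho''$. A long region equals the result of its run in $A(P,m)$. This is true for all long regions, whether or not they can be reached from an application of (R4).

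\subsection{Elementary observations}

Let ${\cal X}$ consist of the empty word and of all admissible words without boundaries, which end with $\kappa=1$ and are not regions. Define ${\cal Y}$ in the same way, with ``start with $\lambda=1$'' in place of ``end with $\kappa=1$''. The words in ${\cal X}$ and in ${\cal Y}$ are shorter than $2L$.

\begin{lemma}\label{struct} The following statements hold$:$
\begin{itemize}\itemsep=-2pt
\item[\rm (\ref{struct}.1)] every admissible word of length at least $4L$ has a unique factorization $xwy$ with $x\in{\cal X}$, $w\in\W$, $y\in{\cal Y}$, and all such products are admissible$;$
\item[\rm (\ref{struct}.2)] if $f(ab)=\pm cd$, then for any words $u$ and $v$, $uabv\in\W$ if and only if $ucdv\in\W;$
\item[\rm (\ref{struct}.3)] exactly two letters have $\kappa=1;$
\item[\rm (\ref{struct}.4)] in $A(P,m)$, a short region does not depend on the position of its head, and every region is an alternating function of the $m$ tickets in each of its blocks.
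\end{itemize}
\end{lemma}

\begin{proof} Cutting a word at its boundaries gives (\ref{struct}.1). In (R2)--(R6) the pair $cd$ is admissible, $\lambda(c)=\lambda(a)$ and $\kappa(d)=\kappa(b)$. These indices alone decide admissibility with the outer neighbours, and whether the pair can start or end a word from $\W$. This gives (\ref{struct}.2).

A letter with $\kappa=1$ is a right letter or an idle head. Its cell number is $L$, so it has no contents. This gives (\ref{struct}.3).

By (R2), an idle head can be placed anywhere in its region. By (R3), swapping two adjacent tickets of a short region then changes the sign, and equal adjacent tickets give zero. Any two tickets can be made adjacent. Hence (\ref{struct}.4) holds for short regions. It follows for long regions, because a run neither reads nor moves tickets.
\end{proof}

\section{The embedding of $A(P,16m)$ in $A(P,m)$}\label{s4}

\subsection{Codes}

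The {\it core} of a letter is the letter with its ticket, if any, omitted. We encode the core of a letter of $\Sigma(P,m)$ by a binary string of length $5m^2$, called its {\it code}. The string consists of
\begin{itemize}\itemsep=-2pt
\item two bits for the kind of the letter, {\it the first of which is $1$ exactly for heads};
\item $m^2+2$ bits for each of $\lambda$ and $\kappa$, and $2m^2+1$ bits for the clock;
\item $m$ bits for each of the state, the hand, the tape symbol and the register, and one bit for the flag.
\end{itemize}
This makes $4m^2+4m+8\leq5m^2$ bits. Absent fields and the remaining bits are filled with zeros.

Write $\Sigma^+=\Sigma(P,m^+)$, $f^+=f_{P,m^+}$, $A^+=A(P,m^+)$, $A=A(P,m)$ and $L^+=2^{(m^+)^2}=L^{256}$. By (\ref{par}), the code of a letter of $\Sigma^+$ has length exactly $S$.

We say that a short region over $\Sigma$ {\it represents} $a\in\Sigma^+$ if its $S$ tape symbols spell the code of $a$, and its register holds the ticket of $a$, or $0$ if $a$ has no ticket. A short region is {\it valid} if it represents a letter. This letter is then unique. Validity depends only on the tape symbols and on whether the register is zero.

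\subsection{The choice of the program}

\begin{lemma}\label{prog} There are a program $P$ and $m_0\geq\max\{|P|,10\}$ such that the following holds for every $m\geq m_0$. Let a long region $\rho$ be obtained by {\rm (R4)} from two short regions.
\begin{itemize}\itemsep=-2pt
\item[\rm (\ref{prog}.1)] If one of the two regions is not valid, the result of the run of $\rho$ is $0$.
\item[\rm (\ref{prog}.2)] Suppose that they represent $a$ and $b$. If $f^+(ab)=0$, the result is $0$. If $f^+(ab)=\epsilon cd$, the result is $\epsilon\rho'\rho''$, where $\rho'$ represents $c$ and $\rho''$ represents $d$.
\end{itemize}
\end{lemma}

\begin{proof} We describe a machine which finds on its read-only track a string $P'\#{\rm bin}(m^+)$, where $P'$ is an {\it arbitrary} program with $|P'|\leq m$. It treats $P'$ as data. Its writable alphabet consists of $0$, $1$ and of symbols providing a fixed number of auxiliary tracks. It starts at the position $L$ and proceeds as follows.

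{\it Step }1. It aborts if a tape symbol in either block differs from $0$ and $1$. It copies the $S$ tape symbols of the second block to an auxiliary track of the first block, and remembers which of the two registers are zero.

{\it Step }2. Using only the first $S$ cells, it checks that the two strings are codes of letters of $\Sigma(P',m^+)$. It also checks that each register is non-zero exactly when the corresponding letter has a ticket. It aborts if a check fails.

{\it Step }3. In the same cells it finds which of (R1)--(R7) applies to the two letters under the rule $f_{P',m^+}$. This depends only on their cores. Except in the case (R3), the cores also determine whether the value of the rule is zero, as well as its sign and the two new cores. If the value is zero, the machine aborts. Otherwise it writes the new codes in the two blocks and erases the auxiliary tracks. In the case (R3) it keeps the old codes, erases the auxiliary tracks and takes the sign to be minus.

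{\it Step }4. In the case (R3) only, it requests an exchange at the first register, then at the second, and then at the first again. If the tickets are $u$ and $v$, the triple (hand, first register, second register) changes as
$$
(0,u,v)\to(u,0,v)\to(v,0,u)\to(0,v,u).
$$
The worker fails at the second exchange if $u=v$, and does not fail otherwise.

{\it Step }5. It returns to the position $L$ in the state ${\tt stop}_\epsilon$, where $\epsilon$ is the sign found in Step~3.

We check that this can be done with the available space and time. The definition of $f_{P',m^+}$ in Section~\ref{s3} is explicit and involves one step of $P'$ only. Accordingly, Steps~2 and~3 consist of a bounded number of the following operations on strings of length $O(S)$: computing $(m^+)^2$ and its fixed multiples; splitting a code into fields; copying, comparing and adding binary integers; extracting one symbol of $P'\#{\rm bin}(16m^+)$; and looking up a state, a symbol or an instruction in $P'$. Each of them can be done in time polynomial in $S$ within $S$ cells with a fixed number of tracks. The other actions require $O(S)$ passes over the positions $1,\dots,3L/2$, and the read-only bits allow the machine to find the cells it needs. Thus it makes $S^{O(1)}+O(SL)$ steps. This is less than $L^2$ for all sufficiently large $m$, so the clock does not run out.

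The machine just described has a finite table, which depends neither on $P'$ nor on $m$. Let $P$ be this table, and take $m_0$ large enough. In the algebra $A(P,m)$ the workers execute $P$ and scan $P\#{\rm bin}(m^+)$. Hence they perform Steps~1--5 with $P'=P$.

Finally, the flag is set only in Step~4. In that case $b$ is a head, so the first symbol of its code is $1$, and (R6) does not give zero. This proves (\ref{prog}.1) and (\ref{prog}.2).
\end{proof}

From now on $P$ and $m_0$ are those of Lemma~\ref{prog}, and $m\geq m_0$.

\subsection{Encoding and decoding}

For $a\in\Sigma^+$, let $E(a)$ be the short region which represents $a$, has its head in the first cell, and has the tickets $1,\dots,m$ in this order. Extend $E$ to words multiplicatively.

In the opposite direction, we define for $w\in\W$ an element $\pi(w)$, which is zero or a signed word over $\Sigma^+$. If a short region $\rho$ represents $a$ and its tickets form a permutation $\sigma$ of $1,\dots,m$, we set $\pi(\rho)=\sgn(\sigma)a$. For all other short regions $\pi(\rho)=0$. For a long region we set $\pi(\rho)=\epsilon\pi(\rho')\pi(\rho'')$ if its run has the result $\epsilon\rho'\rho''$, and $\pi(\rho)=0$ if the result is $0$. Finally, $\pi$ is extended to $\W$ multiplicatively. If $\pi(w)\neq0$, it has one letter for each block of $w$.

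\begin{proposition}\label{emb} The map $E$ induces an injective algebra homomorphism $A^+\to A$, which multiplies degrees by $L$. Furthermore,
\begin{equation}\label{Epi}
w=E(\pi(w))\ \ \text{in $A$ for every $w\in\W$ of length at least $2L$.}
\end{equation}
\end{proposition}

\begin{proof} In $E(a)E(b)$ we can move the first head to the cell $L$, apply (R4), and perform the run. By (\ref{prog}.2) and (\ref{struct}.4), this gives $E(a)E(b)=E(f^+(ab))$ in $A$. Hence $E$ is a homomorphism.

Set $\pi(w)=0$ for words $w\notin\W$, and consider $\pi$ as a linear map $\K\langle\Sigma\rangle\to A^+$. We claim that
\begin{equation}\label{resp}
\pi(u\,ab\,v)=\pi(u\,f(ab)\,v)\quad\text{in $A^+$}
\end{equation}
for all letters $a,b$ and all words $u,v$. By (\ref{struct}.2), we may assume that $uabv\in\W$. For (R1), (R5) and (R6), the equality follows from the definition of $\pi$ on long regions. For (R2), (R3) and (R7), it is clear.

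It remains to consider (R4), which merges short regions $\rho'$ and $\rho''$. If one of them is not valid, both sides of (\ref{resp}) vanish by (\ref{prog}.1). If one of them has a repeated ticket, both sides vanish because a run leaves tickets in place. Otherwise $\pi(\rho')\pi(\rho'')=\epsilon a'a''$ with $a',a''\in\Sigma^+$. By (\ref{prog}.2), the value of $\pi$ on the merged region is $\epsilon f^+(a'a'')$. These two elements coincide in $A^+$, which proves (\ref{resp}).

Thus $\pi$ induces a linear map $A\to A^+$. Since $\pi(E(v))=v$ for each non-empty word $v$, the homomorphism $E$ is injective.

To prove (\ref{Epi}), replace each long region of $w$ by the result of its run. This changes neither side, so we may assume that $w$ is a product of at least two short regions. If one of them is not valid, we merge it with a neighbour and get $w=0$ by (\ref{prog}.1), while $\pi(w)=0$ by definition. If all are valid, (\ref{Epi}) follows from (\ref{struct}.4).
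\end{proof}

\section{Proof of Theorem~\ref{main}}\label{s5}

We shall show that $f=f_{P,m_0}$ has the required properties. Set $m_j=16^jm_0$ and $L_j=2^{m_j^2}$, so that $L_{j+1}=L_j^{256}$.

\subsection{The dimensions of the graded components}

The generators of a quadratic algebra are non-zero. By Proposition~\ref{emb} applied $j$ times, a generator of $A(P,m_j)$ has a non-zero image of degree $L_0\dots L_{j-1}$ in $A(P,m_0)$. These degrees are unbounded, and $A(P,m_0)$ is generated in degree $1$. This proves (\ref{main}.1).

Next, there is a constant $c_1\geq1$, independent of $m$, such that $\Sigma(P,m)$ has at most $L^{c_1}$ admissible words of length at most $6L$. Indeed, such a word contains a bounded number of heads and boundaries. Its marks are determined by its length, by the mark of its first letter, and by the positions and marks of its heads. This leaves $L^{O(1)}$ possibilities. Each cell number occurs in it at most six times. So its contents can be chosen in at most $\bigl(|\Gamma|^Sm^m(m^++1)\bigr)^6$ ways, which is $L^{O(1)}$ by (\ref{par}).

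For real $s\geq0$, let $g_j(s)$ be the sum of the dimensions of the components of $A(P,m_j)$ of degrees at most $s$. By (\ref{struct}.1) and (\ref{Epi}), an admissible word of length $n\geq6L$ is equal in $A$ to $0$ or to $\pm xE(v)y$, where $x\in{\cal X}$, $y\in{\cal Y}$ and $|v|\leq n/L$. Words which are not admissible are zero. Hence
$$
g_j(s)\leq L_j^{c_1}+L_j^{2c_1}g_{j+1}(s/L_j)\leq L_j^{3c_1}g_{j+1}(s/L_j),
$$
and $g_j(s)\leq L_j^{c_1}$ for $s\leq L_j$. Given $n\geq L_0$, choose $j\geq1$ with $L_0\dots L_{j-1}\leq n<L_0\dots L_j$. Then
$$
g_0(n)\leq(L_0\dots L_{j-1})^{3c_1}L_j^{c_1}\leq n^{3c_1}L_{j-1}^{256c_1}\leq n^{259c_1}.
$$
Increasing the exponent to cover the finitely many $n$ with $2\leq n<L_0$, we get (\ref{main}.2).

\subsection{Passing to the next algebra}

\begin{lemma}\label{step} If $A^+$ satisfies $\Nil(3D)$, then $A$ satisfies $\Nil(D)$.
\end{lemma}

\begin{proof} Let $Y$ be a $D$-matrix over $A$. For $a\in\Sigma$, define a matrix $\mu(a)$ with blocks from $M_D(C)$, indexed by $\{\varnothing\}\cup\Sigma$. Its only non-zero blocks are
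$$
\mu(a)_{\varnothing,\varnothing}=Y_a,\qquad\mu(a)_{\varnothing,a}=I_D,\qquad\mu(a)_{b,\varnothing}=Y_{ba}\quad(b\in\Sigma).
$$
The index $b$ records that the first letter $b$ of a two-letter piece has been read. Extend $\mu$ to words multiplicatively. By (\ref{Yn}),
$$
Y^{[n]}=\sum_{|w|=n}\mu(w)_{\varnothing,\varnothing}\,w,
$$
and only admissible words contribute.

If a word $w$ ends with the letter $a$, then the non-zero blocks of $\mu(w)$ lie in the columns $\varnothing$ and $a$. Let $J$ consist of $\varnothing$ and of the two letters from (\ref{struct}.3). Each region and each non-empty word from ${\cal X}$ ends with one of these two letters. Therefore
$$
\mu(x\rho_1\dots\rho_ky)_{\varnothing,\varnothing}=\mu(x)_{\varnothing,J}\,\mu(\rho_1)_{J,J}\dots\mu(\rho_k)_{J,J}\,\mu(y)_{J,\varnothing}
$$
for $x\in{\cal X}$, $y\in{\cal Y}$ and regions $\rho_1,\dots,\rho_k$. Put
$$
\widetilde Y=\sum_\rho\mu(\rho)_{J,J}\,\pi(\rho),
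$$
where the sum is over all regions. Each $\pi(\rho)$ is zero or a signed piece, so $\widetilde Y$ is a $3D$-matrix over $A^+$. By (\ref{struct}.1) and (\ref{Epi}), for $n\geq6L$ we have
$$
Y^{[n]}=\sum\bigl(\mu(x)_{\varnothing,J}\,x\bigr)\,E\bigl(\widetilde Y^{[k]}\bigr)\,\bigl(\mu(y)_{J,\varnothing}\,y\bigr),
$$
where the sum is over $x\in{\cal X}$, $y\in{\cal Y}$ and $k$ such that $|x|+kL+|y|=n$. Let $N\geq2$ be provided by $\Nil(3D)$ for $A^+$. Then all terms vanish for $n\geq(N+4)L$.
\end{proof}

\subsection{Main case: $m$ is large compared with $D$}

A long region is called {\it noisy} if, at some moment of its run, the worker has a register and its instruction requests an exchange. All other regions, including the short ones, are {\it quiet}.

\begin{lemma}\label{quiet} Let $\rho$ be a region.
\begin{itemize}\itemsep=-2pt
\item[\rm (\ref{quiet}.1)] Suppose that $\rho$ is quiet, and replace its non-zero register values by arbitrary non-zero values. Then it remains quiet. If $\pi(\rho)$ was zero, it remains zero. Otherwise the tickets in $\pi(\rho)$ are the corresponding register values, and nothing else in $\pi(\rho)$ changes.
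\item[\rm (\ref{quiet}.2)] If $\rho$ is noisy and $\pi(\rho)\neq0$, then the second letter of $\pi(\rho)$ is a head.
\end{itemize}
\end{lemma}

\begin{proof} The run of a quiet long region never changes a register and only sees whether it is zero. Validity also depends on a register only in this way. This gives (\ref{quiet}.1).

In the situation of (\ref{quiet}.2), an exchange is carried out, and the flag is $1$ from then on. Since the result of the run is non-zero, (R6) shows that the first tape symbol of the second block is $1$ at the end. This block is valid, so it represents a head.
\end{proof}

\begin{lemma}\label{kill} If $m\geq8D^2$, then $A$ satisfies $\Nil(D)$.
\end{lemma}

\begin{proof} Let $Y$ be a $D$-matrix and $n\geq4L+4LL^+$. In (\ref{Yn}) we need only consider sequences of pieces whose product is an admissible word. Write this word as $xwy$, as in (\ref{struct}.1). Call two sequences {\it similar} if they are cut into pieces at the same places and differ only in the non-zero register values of quiet regions of $w$. By (\ref{quiet}.1), this is an equivalence relation. Within a class, each of these values ranges independently over $U=\{1,\dots,m^+\}$. We shall show that each class contributes zero to (\ref{Yn}).

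Fix a class. By (\ref{Epi}), $xwy=xE(\pi(w))y$ in $A$. By (\ref{quiet}.1), either $\pi(w)=0$ throughout the class, or $\pi(w)=\epsilon v$, where the sign $\epsilon$ and the cores of the letters of $v$ are constant on the class. If $\pi(w)=0$ or if $v$ is not admissible, there is nothing to prove.

Otherwise, since $|v|\geq4L^+$, the word $v$ contains a region $R$ over $\Sigma^+$. We choose $R$ at the same place for the whole class. Its first $m^+$ letters carry tickets. They come from $m^+$ consecutive blocks of $w$, which we call {\it marked}. A marked block is {\it good} if it lies in a quiet region and the piece containing its register contains no worker. This property is constant on the class.

We count the good blocks. If a noisy region contains a marked block, then its second block corresponds to a letter of $R$. By (\ref{quiet}.2), this letter is a head. Since $R$ has only one head, there is at most one such noisy region, and it contains at most two marked blocks. At most two further marked blocks share a long region with an unmarked block. Each of the remaining marked blocks is either a short region, and then it is good, or one of two marked halves of a quiet long region. A long region has just one worker, so at least one of these two halves is good. Thus the number of good blocks is at least
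$$
\frac{m^+-4}2=8m-2>55D^2.
$$

The {\it frame} of a good block is the piece containing its register, with the value of the register erased. This piece occupies the cell $L/2$ alone, or together with one of the cells $L/2\pm1$. These cells have no contents apart from the register. A letter with a given cell number which is not a worker has one of five marks: two left marks, two right marks and one idle head. Hence there are at most $5+5^2+5^2=55$ frames.

It follows that we can select $t=D^2+1$ good blocks with the same frame. Let $z(u)$ be the piece obtained by putting the value $u\in U$ in this frame. Fix all the register values except the values $u_1,\dots,u_t$ in the selected blocks. The coefficient in (\ref{Yn}) then has the form
$$
B_0Y_{z(u_1)}B_1\dots Y_{z(u_t)}B_t,
$$
where $B_0,\dots,B_t\in M_D(C)$ do not depend on $u_1,\dots,u_t$. The corresponding element of $A$ is $\epsilon xE(v)y$. By (\ref{quiet}.1), it depends on $u_1,\dots,u_t$ only through $t$ of the tickets in the first block of $R$. By (\ref{struct}.4) applied to $A^+$, it is an alternating function of $u_1,\dots,u_t$. Now Lemma~\ref{cap} shows that the sum over $u_1,\dots,u_t$ is zero. Summing over the remaining register values, we see that the class contributes zero. Hence $Y^{[n]}=0$.
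\end{proof}

We are ready to finish the proof of Theorem~\ref{main}. Given $D$, choose $j$ such that
$$
m_j=16^jm_0\geq8(3^jD)^2,
$$
which is possible since $16>9$. By Lemma~\ref{kill}, $A(P,m_j)$ satisfies $\Nil(3^jD)$. Applying Lemma~\ref{step} $j$ times, we see that $A(P,m_0)$ satisfies $\Nil(D)$. Since $D$ is arbitrary, Lemma~\ref{lin} gives (\ref{main}.3). This completes the proof of Theorem~\ref{main}.

\section{Corollaries on algebraic algebras and periodic groups}\label{s6}

Let $A$ be the algebra of Theorem~\ref{main}.

\begin{proof}[Proof of Corollary~$\ref{kur}$] Each element of $A$ is $\alpha+a$ with $\alpha\in\K$ and $a\in A_+$, so it is a root of $(t-\alpha)^N$ for some $N$. Thus $A$ is algebraic. The non-unital algebra $A_+$ has the same finite presentation as $A$. It is nil, hence Jacobson radical, and it is not nilpotent by (\ref{main}.1).
\end{proof}

For a unital associative ring $B$, let $\St_n(B)$ be the Steinberg group and let $K_2(n,B)$ be the kernel of the natural map $\St_n(B)\to GL_n(B)$. We use the following known facts.
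\begin{itemize}\itemsep=-2pt
\item[(a)] If $B$ is a finitely presented ring and $n\geq4$, then $\St_n(B)$ is finitely presented \cite{KM}.
\item[(b)] If $B$ is a local ring, not necessarily commutative, and $n\geq3$, then the map $K_2(n,B)\to K_2(B)$ is injective \cite{vdK}. Also, $K_2(\F_p)$ is trivial \cite{Mi}.
\item[(c)] If $B$ is an $\F_p$-algebra, then the kernel $NK_2(B)$ of the map $K_2(B[t])\to K_2(B)$ induced by $t\mapsto0$ is a $p$-primary torsion group \cite{We}.
\end{itemize}

\begin{proof}[Proof of Corollary~$\ref{grp}$] Take $\K=\F_p$. Then $A$ is a finitely presented ring, and it is local since $A_+$ is nil. Let $G$ be the kernel of $\St_5(A)\to\St_5(\F_p)$. By (b), the group $\St_5(\F_p)$ is finite. Hence $G$ is finitely presented by (a). It is infinite, because its image in $GL_5(A)$ contains the elementary matrices $e_{12}(a)$ for all $a\in A_+$.

Let $g\in G$. Its image in $GL_5(A)$ is $I+Z$ with $Z\in M_5(A_+)$. By (\ref{main}.3), $Z$ is nilpotent. Hence $g^{p^s}\in K_2(5,A)$ for some $s$. By (b), it remains to show that $K_2(A)$ is a $p$-primary torsion group.

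Let $\phi:A\to A[t]$ be the homomorphism sending $a\in A_n$ to $at^n$. Its composition with $t\mapsto0$ factors through $\F_p$. So $\phi$ maps $K_2(A)$ into $NK_2(A)$. Its composition with $t\mapsto1$ is the identity, so this map is injective. It remains to apply (c).
\end{proof}

We conclude with two remarks on the shape of the relations and one question.

\begin{remark} The ideal of relations of $A$ has no finite Gr\"obner basis, for any order on monomials. Indeed, if it had one, the infinite set of normal words would be defined by finitely many forbidden subwords. It would then contain all powers of some non-empty word, and this word would not be nilpotent. In particular, $A$ is not a PBW-algebra.
\end{remark}

\begin{remark} The signs in the relations cannot be avoided in characteristic zero. Suppose that all relations of an algebra have the shape $ab=0$ or $ab=cd$. Then the non-zero classes of words form a basis, and the $n$-th power of the sum of the generators involves each basis element of degree $n$ with a positive integer coefficient. So the sum of the generators is nilpotent only if the algebra is finite dimensional.
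\end{remark}

We have made no attempt to reduce the number of generators or the exponent in (\ref{main}.2). We do not know whether an infinite dimensional Koszul algebra can have a nil augmentation ideal.

\end{document}
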